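\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\oh}{\tfrac12}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\fs}{\mathfrak s}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cof}{cof}

\begin{document}

\title[Wrinkling of a sheet of arbitrary shape]{Wrinkling of a thin sheet of arbitrary shape bonded to a curved substrate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a F\"oppl--von K\'arm\'an sheet or shallow shell of thickness $h$ and arbitrary shape, held near an arbitrary surface by a Winkler substrate of stiffness $k$. We identify the $\Gamma$-limit of its rescaled energy. For a naturally flat sheet the result covers $k\sim h^{-\beta}$ for all $-2<\beta\le2$, which is the whole range of power laws in which fine wrinkles are expected. For a curved shell it covers $-2/3<\beta\le2$. General geometries were previously understood only for $4/3<\beta<2$, a range that excludes liquid substrates. As consequences, we justify the Gauss--Euler elastica principle, and we derive the maximum coverage problem for floating shells under hypotheses compatible with the experiments. We also show that curvature along the wrinkles does not stiffen the ground state: to leading order it changes neither the energy nor the wavelength, even when the predicted curvature-induced stiffness is much larger than $k$. The upper bound uses exactly isometric wrinkle domains joined by origami walls, whose creases are then rounded without stretching.
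\end{abstract}

\maketitle

\section{Introduction}

A thin sheet that is pressed onto a surface of different Gaussian curvature has too much length in some directions, and it disposes of the excess by wrinkling. Bending favors long waves and the substrate favors short ones. If the bending modulus is $h^2$ and the substrate stiffness is $k$, the best one-dimensional compromise has wavelength $2\pi(h^2/k)^{1/4}$, and it costs $4h\sqrt k$ per unit of excess length. This suggests a simple macroscopic theory: the sheet positions itself so as to minimize the total excess, and pays for it at the one-dimensional rate.

There are good reasons to doubt this theory. A sheet of general shape needs wrinkles in several directions, and the walls where they meet tend to stretch. Wrinkles whose crests follow a curved substrate stretch as well. Both effects are measured against the small quantity $h\sqrt k$, so they become more dangerous as the substrate gets softer. We prove that the simple theory is nevertheless correct. For a flat sheet it remains correct for every power law $k\sim h^{-\beta}$ that gives a vanishing wavelength and a vanishing cost.

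Geometrically incompatible confinement has been studied in many settings, among them sheets on drops and deformable spheres \cite{King,HD}, stamped plates \cite{Hure}, and floating shells \cite{Aharoni,T+}. Our starting point is the work of Bella and Kohn \cite{BK} on a disk bonded to a sphere with $k\sim h^{-2}$. They identified the leading-order energy through a one-dimensional effective functional, and estimated the next correction. Bella and Rom\'an \cite{BR} extended this analysis to $k\sim h^{-\beta}$, $0<\beta\le2$. Both papers rely on the rotational symmetry of the data. For general confinement problems, Davidovitch, Sun and Grason \cite{DSG} proposed the \emph{Gauss--Euler elastica} principle, according to which the stretching energy is negligible compared with the bending energy. They supported it by simulations and by an ansatz, and left its proof open.

The closest result to ours is due to Tobasco \cite{T}. For a shallow shell with strictly star-shaped planform on a flat substrate, he proved $\Gamma$-convergence to a convex problem, now called the \emph{maximum coverage problem}. Its solutions predict the patterns of floating shells with remarkable success \cite{T+}. His derivation requires $(h^2/k)^{1/10}\ll h\sqrt k+\gamma\ll1$, where $\gamma$ is the surface tension. For $\gamma=0$ this means $4/3<\beta<2$, whereas a liquid substrate has $\beta=1$. Neither the experiments nor the simulations in \cite{T+} satisfy this requirement, and that paper asks for the largest regime in which the limit problem can be derived.

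Theorem~\ref{thm} below extends the derivation, for all shells, to a regime compatible with those experiments and simulations. For flat sheets it answers the question completely at the level of power laws. It also gives the effective functional of \cite{BK} for general geometries.

A further question, raised in \cite{BK}, is the order at which curvature along the wrinkles is felt. According to the local wavelength law \cite{Paulsen,DSG}, a radius of curvature $R$ along the crests replaces $k$ by $k+R^{-2}$. This would change the leading-order energy as soon as $k$ is bounded. We find that for energy minimizers no such change occurs (Corollary~\ref{cor}).

Section~\ref{sec:model} describes the model and states the results. Section~\ref{sec:lb} proves the lower bound, which is the easy half. Section~\ref{sec:ub} reduces the upper bound to two propositions: one constructs a creased pattern, and the other rounds its creases. Section~\ref{sec:ori} develops the tools they share, and Sections~\ref{sec:pattern} and~\ref{sec:round} prove them.

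\section{The model and the main results}\label{sec:model}

Let $\Omega\subset\R^2$ be a bounded Lipschitz domain. The natural shape of the sheet is the graph of $p$, and the substrate is the graph of $q$. We assume $p,q\in W^{2,\infty}(\Omega)$ and extend both to $\R^2$ with compact support. For an in-plane displacement $u\in H^1(\Omega;\R^2)$ and a height $w\in H^2(\Omega)$ put
\[
G(u,w):=e(u)+\oh\nabla w\otimes\nabla w,\qquad \eps(u,w):=G(u,w)-G(0,p),\qquad g:=G(0,p)-G(0,q),
\]
where $e(u)$ is the symmetric gradient. In nondimensional form the energy is
\begin{equation}\label{energy}
E(u,w):=\int_\Omega|\eps(u,w)|^2+h^2|\nabla^2(w-p)|^2+k|w-q|^2+\gamma\tr\big(g-e(u)\big)\,dx .
\end{equation}
The four terms account for stretching, bending, the substrate, and a surface tension $\gamma\ge0$ pulling at the edge. The model of \cite{BK} has $\Omega=B_{r_0}$, $p=0$, $q=-|x|^2/2R$, $k=\alpha_sh^{-2}$ and $\gamma=0$. That of \cite{T} has $q=0$, up to normalization.

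The natural length and energy scales are
\[
\lambda:=(h^2/k)^{1/4},\qquad \tau:=h\sqrt k,\qquad \sigma:=4\tau+\gamma .
\]
We consider a sequence of parameters, whose index we suppress, such that
\begin{equation}\label{A}
\lambda\to0,\qquad \gamma\to0,\qquad \gamma/k\to0,\qquad \sigma\to\sigma_0\in[0,\infty).
\end{equation}

The effective functional splits the macroscopic strain $e(u)-g$ into an elastic part and a part absorbed by wrinkles. For $u$ in the space $BD(\Omega)$ of displacements of bounded deformation, let
\begin{equation}\label{F}
F(u):=\inf\Big\{\frac1{\sigma_0}\int_\Omega|\eps|^2\,dx+\tr\mu(\Omega)\ :\ e(u)-g=\eps-\mu,\ \ \eps\in L^2,\ \ \mu\ge0\Big\}.
\end{equation}
Here $\mu$ is a finite measure with values in the nonnegative symmetric matrices. If $\sigma_0=0$, the first term is replaced by the constraint $\eps=0$. In that case $F(u)=\tr(g-e(u))(\Omega)$ when $e(u)\le g$, and $F(u)=\infty$ otherwise; this is the maximum coverage functional. If $k=\alpha_sh^{-2}$, pointwise minimization in $\mu$ shows that $\sigma_0F$ has density $W_{\rm rel}(a_1)+W_{\rm rel}(a_2)$. Here $a_1,a_2$ are the eigenvalues of $e(u)-g$, and
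\[
W_{\rm rel}(a)=\min_{t\ge0}\,\big[(a+t)^2+4\alpha_s^{1/2}t\big]
\]
is the function found in \cite{BK}.

\begin{theorem}\label{thm}
Assume \eqref{A}, and assume that for a fixed exponent $m$
\begin{equation}\label{B}
\sigma\ge\lambda^m,\qquad\text{where $m$ is arbitrary if $p=0$, and $m<4$ otherwise.}
\end{equation}
Then $E/\sigma$ $\Gamma$-converges to $F$, in the following sense.
\begin{enumerate}[(i)]
\item If $E(u_h,w_h)\le C\sigma$, then $w_h\rightharpoonup q$ in $H^1$. After subtracting infinitesimal rigid motions, $u_h$ is bounded in $BD(\Omega)$ and precompact in $L^1$.
\item If $u_h\to u$ in $L^1$, then $\liminf E(u_h,w_h)/\sigma\ge F(u)$.
\item For every $u\in BD(\Omega)$ there are $u_h\to u$ in $L^1$ and $w_h\to q$ in $L^2$ such that $E(u_h,w_h)/\sigma\to F(u)$.
\end{enumerate}
In particular $\inf E=\sigma\,(\min F+o(1))$, and limits of almost minimizers of $E/\sigma$ minimize $F$.
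\end{theorem}

The hypothesis of \cite{T} reads $\sigma\gg\lambda^{2/5}$. Since $\sigma\ge4k\lambda^2$, our condition \eqref{B} holds automatically whenever $k$ stays bounded away from zero. For $k\sim h^{-\beta}$ and $\gamma=0$, the theorem applies if $-2<\beta\le2$ and $p=0$, or if $-2/3<\beta\le2$ and $p$ is arbitrary. Outside the first interval, either $\lambda$ does not tend to zero or wrinkling costs more than compression. The parameter ranges reported in \cite{T+} give $\lambda^4<10^{-5}$ and $\sigma>4\cdot10^{-4}$ for the experiments, and $k>6$ for the simulations.

The theorem also gives information on the fine structure of minimizers.

\begin{corollary}\label{cor}
Assume \eqref{A} and \eqref{B}, with $\gamma=0$ and $\sigma_0=0$. Let $E(u_h,w_h)\le\inf E+o(\tau)$ and $v_h:=w_h-q$. Then
\begin{equation}\label{fine}
\int_\Omega|\eps(u_h,w_h)|^2\,dx=o(\tau),\qquad \int_\Omega\big|\lambda\Delta v_h+\lambda^{-1}v_h\big|^2\,dx\to0 .
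\end{equation}
Every weak-$*$ limit point of $\oh\nabla v_h\otimes\nabla v_h$ in $\Omega$ equals $g-e(u)$ for some minimizer $u$ of $F$. For a flat disk of radius $r_0$ on a sphere of radius $R$, with $k\sim h^{-\beta}$ and $-2<\beta<2$,
\begin{equation}\label{disk}
\inf E=\Big(\frac{\pi r_0^4}{3R^2}+o(1)\Big)\,h\sqrt k .
\end{equation}
\end{corollary}

If $\det\nabla^2p\not\equiv\det\nabla^2q$, then $g$ is not a symmetric gradient and $\min F>0$. The second relation in \eqref{fine} then says that the wrinkles have wavenumber $1/\lambda$, and it shows that bending carries a fixed fraction of the energy. The first relation is therefore the Gauss--Euler elastica principle.

Formula \eqref{disk} follows from \cite{BR} when $\beta>0$. For $\beta\le0$ the local wavelength law would put $k+R^{-2}$ in place of $k$, both in \eqref{disk} and in $\lambda$. That law therefore fails for minimizers. Our construction avoids the extra stiffness by replacing the substrate with a polyhedron, so that the crests are straight and turn only in thin walls. This is reminiscent of the observed transition from wrinkles to crumples \cite{King,Timounay}. Our results concern global minimizers of \eqref{energy}, however, and do not say which state a given loading path selects.

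Some condition like \eqref{B} is needed. Consider the disk on the sphere with $\gamma=0$, fix $\lambda$, and let $h\to0$. If $\inf E\le C\tau$, one obtains a limit $w\in H^2$ with $\det\nabla^2w=0$, $\|w-q\|_{L^2}\le C'\lambda$ and $\|w-q\|_{H^1}\le C'$, where $C'$ does not depend on $\lambda$. Such a $w$ is developable \cite{Pakzad}, hence affine along some radius. For small $\lambda$ this contradicts the trace inequality on that radius. So the theorem fails if $\sigma\to0$ fast enough relative to $\lambda$. We do not claim that the restriction $m<4$ for curved shells is sharp. It comes only from approximating $p$ by a polyhedron in \eqref{shell}.

\section{The lower bound}\label{sec:lb}

We write $\lesssim$ for an inequality whose constant is independent of $h,k,\gamma$. We write $\|\cdot\|$ for the norm of $L^2(\Omega)$ and $\odot$ for the symmetrized tensor product. This section adapts the argument of \cite{T} and does not use \eqref{B}.

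\begin{proof}[Proof of Theorem~\ref{thm}, parts (i) and (ii)]
Drop the index and put $v=w-q$, $\eps=\eps(u,w)$. Then
\begin{equation}\label{eu}
e(u)-g=\eps-\nabla q\odot\nabla v-\oh\nabla v\otimes\nabla v ,
\end{equation}
and therefore
\[
\frac E\sigma=\frac{\|\eps\|^2}\sigma+\frac\tau\sigma\Big(\lambda^2\|\nabla^2(w-p)\|^2+\lambda^{-2}\|v\|^2\Big)+\frac\gamma\sigma\int_\Omega\oh|\nabla v|^2+\nabla q\cdot\nabla v-\tr\eps\,dx .
\]
Suppose $E\lesssim\sigma$. Young's inequality absorbs the two terms without a sign. We also have $\|\nabla v\|^2\lesssim\lambda^2\|\nabla^2v\|^2+\lambda^{-2}\|v\|^2$ by interpolation. Since $4\tau+\gamma=\sigma$, it follows that
\[
\frac{\|\eps\|^2}\sigma+\frac\tau\sigma\lambda^2\|\nabla^2v\|^2+\|\nabla v\|^2\lesssim1,\qquad \|v\|^2\lesssim\frac\sigma k=4\lambda^2+\frac\gamma k\to0 .
\]
By \eqref{eu}, $e(u)$ is bounded in $L^1$. Part (i) follows from the Poincar\'e inequality and compactness in $BD$ \cite{Temam}.

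These bounds show that the two terms without a sign tend to zero, and that $\nabla^2(w-p)$ may be replaced by $\nabla^2v$ with error $o(1)$. Fix $\chi\in C_c^\infty(\Omega;[0,1])$. Integration by parts gives
\[
\int\chi\big(|\nabla^2v|^2-|\Delta v|^2\big)=\int\cof\nabla^2\chi\,\nabla v\cdot\nabla v,\qquad
-2\int\chi v\Delta v=2\int\chi|\nabla v|^2-\int v^2\Delta\chi .
\]
Hence
\[
\int\chi\big(\lambda^2|\nabla^2v|^2+\lambda^{-2}v^2\big)=2\int\chi|\nabla v|^2+\int\chi|\lambda\Delta v+\lambda^{-1}v|^2+o(1).
\]
Against the weight $1-\chi$ we use $|\lambda\Delta v+\lambda^{-1}v|^2\le3(\lambda^2|\nabla^2v|^2+\lambda^{-2}v^2)$. Altogether
\begin{equation}\label{lb}
\frac E\sigma\ge\frac{\|\eps\|^2}\sigma+\frac12\int_\Omega\chi|\nabla v|^2\,dx+\frac\tau{3\sigma}\|\lambda\Delta v+\lambda^{-1}v\|^2-o(1).
\end{equation}
Along a subsequence, $\eps$ converges weakly in $L^2$ (to zero if $\sigma_0=0$), and $\oh\nabla v\otimes\nabla v$ converges weakly-$*$ to some $\mu\ge0$. By \eqref{eu} these limits are admissible in \eqref{F}. Passing to the limit in \eqref{lb} and letting $\chi\uparrow1$ proves (ii).
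\end{proof}

\section{The upper bound}\label{sec:ub}

To match \eqref{lb}, most of the sheet must be covered by wrinkles of wavenumber $1/\lambda$. Where $\mu$ has rank two, this requires domains with different orientations, as in the herringbone patterns of \cite{KN,T}. If the domains are joined by cutoff functions, the walls carry strain of order one. Their area fraction must then be $o(\sigma)$, which is out of reach for soft substrates.

We instead make the walls out of flat facets and sharp creases, with no strain at all. The difficulty then lies in the creases. Replacing each by a ridge of the usual kind \cite{CM} loses a fixed power of $\sigma$, and for an isolated crease with clamped ends such a loss is unavoidable \cite{Venk}. But a crease can borrow length from the vertices at its ends. We use this to round every crease exactly, at the price of creating new creases very near the old vertices. Iteration gives a strain-free surface in $W^{2,r}$, for any given $r<2$. Mollifying it loses an arbitrarily small power of $\lambda$ in the walls, and the small area of the walls pays for this.

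\subsection*{Crease patterns}
A Lipschitz function $w$ on $\R^2$ is \emph{folded} at a point if nearby $w=l\pm|\xi|$, where $l,\xi$ are affine, $\xi$ vanishes at the point, and $\nabla\xi\ne0$. A \emph{crease} $S$ is a maximal open segment of such points; we write $\xi_S$ for its function $\xi$. A \emph{vertex} is a point near which $w$ is piecewise affine, with finitely many pieces, but neither affine nor folded.

A piecewise affine, positively one-homogeneous function $\Psi$ is a \emph{pointed cone} if $\Psi-l$ vanishes only at the origin for some linear $l$. A \emph{star} is a pointed cone together with a positive number, called a \emph{height}, for each of its creases. Two stars are close if they have the same number of creases, and their crease directions, gradients and heights are close.

Let $\cK$ be a compact set of stars and let $\Lambda\ge1$. We call $w$ a \emph{$(\cK,\Lambda)$-pattern} if there are heights $c_S>0$ for its creases, and numbers $a_V>0$ and invertible matrices $A_V$ for its vertices, with the following properties.
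\begin{enumerate}
\item[(P1)] $|\nabla w|\le\Lambda$. The Hessian of $w$ is a measure whose density is bounded by $\Lambda$ and whose singular part is carried by the creases. Every crease joins two vertices.
\item[(P2)] $|A_V|\le\Lambda$ and $a_V|A_V^{-1}|^2\le\Lambda$ in the operator norm. The closed ellipses $Y_V:=V+A_V\overline B_{1/\Lambda}$ are disjoint. On $B_{1/\Lambda}$ we have $w(V+A_Vx)=\text{affine}+a_V\Psi_V(x)$, and the star $\fs_V:=(\Psi_V,(c_S/a_V)_S)$ belongs to $\cK$.
\item[(P3)] If $S$ joins $V$ and $V'$, then $Y_V$ and $Y_{V'}$ both cut across the strip $\{|\xi_S|\le\Lambda^{-2}c_S\}$. On the closed part $Y_S$ of the strip between them, $w=\text{affine}\pm|\xi_S|$. The sets $Y_S$ are disjoint and meet no other ellipse.
\end{enumerate}
Creases are allowed to accumulate. The union $\cN$ of all the $Y_V$ and $Y_S$ lies within distance $1$ of the creases.

For a triangulation of mesh size $\ell$, let $p_\ell,q_\ell,u_\ell$ denote the piecewise affine interpolants. For a symmetric matrix field $\eps$, let $\eps_\ell$ be the piecewise constant field that has, on each edge, the same tangential component as $\eps$ has at the midpoint of that edge.

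\begin{proposition}\label{prop:pattern}
Let $u\in C_c^\infty(\R^2;\R^2)$. Let $\mu$ be Lipschitz, positive definite, and equal to $I$ outside a compact set, and put $\eps=e(u)-g+\mu$. Fix $\delta>0$ and $\theta\in(0,1/6)$. For small $\lambda$ there are a uniformly nondegenerate triangulation of $\R^2$ with mesh size $\ell\sim\lambda^{1-2\theta}$, a Lipschitz pair $(u^0,w^0)$, and a set $\cW$ of walls, such that:
\begin{enumerate}[(a)]
\item $G(u^0,w^0)=G(0,p_\ell)+\eps_\ell$, $\ |\nabla u^0|\lesssim1$, $\ |u^0-u|\lesssim\ell$, and $|w^0-q|\lesssim\lambda$.
\item $w^0(\lambda\,\cdot)/\lambda$ is a $(\cK,\Lambda)$-pattern, with $\cK$ and $\Lambda$ independent of $\lambda$.
\item $\cW$ contains the $2\lambda$-neighborhood of the creases. For every bounded open set $D$ we have $|\cW\cap D|\lesssim\lambda^\theta$ and
\[
\limsup_{\lambda\to0}\int_{D\setminus\cW}\lambda^2|\nabla^2w^0|^2+\lambda^{-2}|w^0-q|^2\,dx\le(4+2\delta)\int_{\overline D}\tr\mu\,dx .
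\]
\end{enumerate}
\end{proposition}

We call $(\psi,\phi)\in H^1_{\rm loc}\times W^{1,4}_{\rm loc}$ a \emph{modification} of $w$ if $G(\psi,w+\phi)=G(0,w)$. Adding a modification to $(u,w)$ leaves the strain unchanged.

\begin{proposition}\label{prop:round}
Let $1<r<2$. Every $(\cK,\Lambda)$-pattern $w$ has a modification $(\psi,\phi)$, vanishing outside $\cN$, such that $w+\phi\in W^{2,r}_{\rm loc}$, $|\phi|\le C$, and
\[
\int_{\cN\cap B_t}|\nabla^2(w+\phi)|^r+|\nabla\phi|^4+|\nabla\psi|^2+|\psi|^2\,dx\le C\,|\cN\cap B_{t+2}|\qquad\text{for all }t>0 .
\]
The constant $C$ depends only on $\cK$, $\Lambda$ and $r$.
\end{proposition}

We also need a density lemma. It is what allows us to dispense with star-shapedness.

\begin{lemma}\label{lem:dense}
Let $(\eps,\mu)$ be admissible for $u\in BD(\Omega)$ in \eqref{F}. There are $u_t$ and $\eps_t$, smooth near $\overline\Omega$, such that $\mu_t:=g+\eps_t-e(u_t)$ is positive definite on $\overline\Omega$ and, as $t\to0$,
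\[
u_t\to u\ \text{ in }L^1,\qquad\|\eps_t\|\le(1+o(1))\|\eps\|,\qquad\int_\Omega\tr\mu_t\,dx\le\tr\mu(\Omega)+o(1).
\]
If $\eps=0$, then $\eps_t=0$.
\end{lemma}

\begin{proof}
A Lipschitz domain has a smooth inward transversal vector field $X$ \cite{HMT}. Thus, for some $c>0$ and all small $t$, the map $\Phi_t=\mathrm{id}+tX$ sends $\overline\Omega$ into $\Omega$, at distance at least $2ct$ from the boundary. Let $\rho$ be a standard mollifier of radius $ct$. Put $u^t=D\Phi_t^T\,(u*\rho)\circ\Phi_t$, and for a matrix field $T$ put $T^t=D\Phi_t^T\,\big((T*\rho)\circ\Phi_t\big)\,D\Phi_t$. Then
\[
e(u^t)=g^t+\eps^t-\mu^t+t\sum_i\big((u_i*\rho)\circ\Phi_t\big)\nabla^2X_i .
\]
Since $BD(\Omega)\subset L^2(\Omega)$ \cite{Temam}, we have $t|u*\rho|\lesssim\sup_x\|u\|_{L^2(\Omega\cap B_{ct}(x))}\to0$. So the last term tends to zero uniformly, as does $g^t-g$. Take $\eps_t=\eps^t$ and $u_t=u^t-\delta_tx$, with $\delta_t\downarrow0$ slowly enough.
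\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm}, part (iii)]
By Lemma~\ref{lem:dense}, a cutoff outside $\overline\Omega$ and a diagonal argument, it suffices to consider $u,\mu,\eps$ as in Proposition~\ref{prop:pattern}, with $\eps=0$ near $\overline\Omega$ if $\sigma_0=0$. We must find $u_h\to u$ and $w_h\to q$ with
\begin{equation}\label{goal}
\limsup\frac{E(u_h,w_h)}\sigma\le\frac{\|\eps\|^2}{\sigma_0}+(1+\delta)\int_\Omega\tr\mu\,dx ,
\end{equation}
the first term being absent if $\sigma_0=0$. We may assume $m\ge2$. Fix $\theta\in(0,1/6)$, with $8\theta<4-m$ if $p\ne0$. Put $\eta=\lambda^{4m+4}$, and choose $r\in(8/5,2)$ so close to $2$ that
\begin{equation}\label{rchoice}
\eta^{1-2/r}\lambda^{\theta/r}\to0 .
\end{equation}

Apply Proposition~\ref{prop:pattern}, then apply Proposition~\ref{prop:round} to $w^0(\lambda\,\cdot)/\lambda$ and scale back. We get a pair $(u^1,w^1)$ that agrees with $(u^0,w^0)$ off $\cW$ and has the same $G$. On a fixed ball $B\supset\overline\Omega$ it satisfies
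\[
u^1\rightharpoonup u\text{ in }H^1,\quad|w^1-q|\lesssim\lambda,\quad\|\nabla w^1\|_{L^4}+\lambda\|\nabla^2w^1\|_{L^r}\lesssim1,\quad\lambda\|\nabla^2w^1\|_{L^r(\cW\cap B)}\lesssim\lambda^{\theta/r}.
\]
With $\rho_\eta$ a mollifier of radius $\eta$, define
\[
u_h:=u^1+(p-p_\ell)\nabla p,\qquad w_h:=w^1*\rho_\eta .
\]

\emph{Stretching.} A direct computation gives
\begin{equation}\label{shell}
\eps(u_h,w^1)=\eps_\ell+(p-p_\ell)\nabla^2p+\oh\nabla(p-p_\ell)\otimes\nabla(p-p_\ell).
\end{equation}
The last two terms vanish if $p=0$. Otherwise they are $O(\ell^2)$, and $\ell^4\sim\lambda^{4-8\theta}=o(\sigma)$. Moreover
\[
\|\eps(u_h,w_h)-\eps(u_h,w^1)\|\lesssim\|\nabla(w_h-w^1)\|_{L^4(\Omega)}\lesssim\eta^{3/2-2/r}\|\nabla^2w^1\|_{L^r(B)}\lesssim\eta^{1/4}/\lambda=\lambda^m .
\]
So the stretching energy, divided by $\sigma$, converges to the first term in \eqref{goal}.

\emph{Bending and substrate.} Split $\nabla^2w^1$ into its parts on and off $\cW$. By Young's inequality and \eqref{rchoice}, the mollification of the first part has $L^2$ norm $o(1/\lambda)$. Mollification does not increase the $L^2$ norm of the second part. Also $\|w_h-w^1\|\lesssim\eta$ and $\int_{\cW\cap B}|w^1-q|^2\lesssim\lambda^{2+\theta}$. By (c), these two terms of $E$ add up to at most $\tau\big((4+2\delta)\int_\Omega\tr\mu+o(1)\big)$.

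\emph{Surface tension.} Since $u_h\rightharpoonup u$ in $H^1$, this term equals $\gamma\big(\int_\Omega\tr(\mu-\eps)+o(1)\big)$. Either $\eps=0$ on $\Omega$, or $\gamma/\sigma\to0$. Adding the three estimates proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
We have $E(u_h,w_h)/\sigma\to\min F$. Take any subsequence along which $u_h\to u$ modulo rigid motions. Then $u$ minimizes $F$, and $\oh\nabla v_h\otimes\nabla v_h\rightharpoonup g-e(u)$ by \eqref{eu}. As $\chi\uparrow1$, the middle term of \eqref{lb} accounts for all of $\min F$. The other two terms must tend to zero, which is \eqref{fine}.

For the disk, $g=-x\otimes x/2R^2$. If $u$ is smooth and $e(u)\le g$, integration along radii shows that the mean of $u\cdot x/|x|$ over the boundary is at most $-r_0^3/6R^2$. By the divergence theorem,
\[
F(u)\ge-\frac{\pi r_0^4}{4R^2}+\frac{\pi r_0^4}{3R^2}=\frac{\pi r_0^4}{12R^2}.
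\]
Equality holds for $u=-|x|^2x/6R^2$. Lemma~\ref{lem:dense} now gives \eqref{disk}.
\end{proof}

\section{Origami}\label{sec:ori}

An \emph{isometry} is a Lipschitz pair with $G(u,w)=0$. An \emph{origami} is an isometry of $\R^2$ that is affine on each \emph{facet} of a locally finite partition into convex polygons, possibly unbounded. We work with the graph $P(x)=(x,u(x),w(x))$ in $\R^5$, and with the nondegenerate quadratic form
\[
Q(x,u,w):=2\,u\cdot x+w^2 .
\]
Its bilinear form is denoted by $\langle\cdot,\cdot\rangle$, and $x$ is called the \emph{base} of the point $(x,u,w)$. Two points are \emph{taut} if $Q(P-P')=0$, and \emph{slack} if $Q(P-P')<0$. An affine pair on a triangle is an isometry exactly when the three corners of its graph are pairwise taut. The function $Q(\cdot-P_*)$ is affine on every taut segment and on the graph of every facet.

Isometries are preserved by translations and by the maps
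\begin{equation}\label{sym}
\begin{aligned}
(x,u,w)&\mapsto(Ax,\ a^2A^{-T}u,\ aw),\\
(x,u,w)&\mapsto\big(x,\ u-wb-\oh(b\cdot x)b+cx^\perp,\ w+b\cdot x\big).
\end{aligned}
\end{equation}
The first multiplies $Q$ by $a^2$, and the second preserves $Q$. Any one facet can thus be normalized to $u=w=0$. This shows that a null vector orthogonal to the graph of a facet is tangent to it.

A slack pair $P,P'$ can be joined by a \emph{tent}, that is, by two taut segments meeting at the \emph{tip}
\begin{equation}\label{tent}
\frac{P+P'}2+\frac{\sqrt{-Q(P-P')}}2\,(0,-b,1),\qquad b=\frac{(w'-w)(x'-x)}{|x'-x|^2}.
\end{equation}

\begin{lemma}\label{lem:basic}
Every origami has the following properties.
\begin{enumerate}[(a)]
\item $Q(P(x)-P(y))\le0$ for all $x,y$.
\item If $Q(P(y)-P_*)\le0$ for all $y$ near the base $x_*$ of $P_*$, then $P_*=P(x_*)$. In particular, the graph contains the segment between any two of its points that are taut.
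\item Near each vertex, $w$ is a translate of a pointed cone.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Parametrize the segment from $x$ to $y$ by $[0,1]$. Then $Q(P(x)-P(y))=(\int w')^2-\int w'^2\le0$.

(b) Taking $y=x_*$ gives $w(x_*)=w_*$. The terms of first order in $y-x_*$ then give $u(x_*)=u_*$. A point on a taut segment between two points of the graph satisfies the hypothesis, by (a).

(c) Move the vertex to $0\in\R^5$ and extend homogeneously. Suppose first that $0$ is not in the convex hull of $\{(x,w(x)):|x|=1\}$. Then a separating linear functional shows that $w$ is pointed. Otherwise $\sum t_iP(x_i)=(0,\bar u,0)$ for some $t_i>0$ and $|x_i|=1$. By (a), $\langle P(y),P(x_i)\rangle\ge0$ for all $y$, and the weighted sum of these numbers is $y\cdot\bar u$. Hence $\bar u=0$ and they all vanish. So $P(x_1)$ is tangent to every facet. Then $w$ is affine or folded, a contradiction.
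\end{proof}

The next lemma is a F\"oppl--von K\'arm\'an version of Brehm's extension theorem \cite{Brehm}. Step~1 is Brehm's argument. Step~2 excludes a degeneracy that would make $u$ discontinuous.

\begin{lemma}\label{lem:brehm}
Let $P_1,\dots,P_n$ have distinct bases $x_i$, and let $Q(P_i-P_j)\le0$ for all $i,j$. Suppose that any three pairwise taut points with collinear bases are collinear in $\R^5$. Then the graph of some origami contains all the $P_i$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:basic}(b) we may delete, one at a time, the middle points of collinear taut triples. So assume that no pairwise taut triple has collinear bases. Put $\zeta(t)=\dist(t,\Z)$. We start from the origami given at $(x,y)\in\R^2$ by
\[
u=(\zeta(y)-x/2,\,-y/2),\qquad w=\zeta(x-\zeta(y)),
\]
and change it finitely many times on bounded sets.

Given $P_*=(x_*,u_*,w_*)$, let $s(x)=Q(P(x)-P_*)$. Then $s\to-\infty$ at infinity, so $O=\{s>0\}$ is bounded. For a facet $\Pi$, let $P_\Pi,w_\Pi,s_\Pi$ denote the affine extensions from $\Pi$. Note that $s_\Pi(x_*)=(w_\Pi(x_*)-w_*)^2$. Call $\Pi$ \emph{bad} for $P_*$ if it meets $O$ and $w_\Pi(x_*)=w_*$.

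\emph{Step 1. If no facet is bad, there is an origami through $P_*$ that agrees with the given one off $O$.}
If $w(x_*)=w_*$, then no facet containing $x_*$ meets $O$, and $P_*$ is already on the graph by Lemma~\ref{lem:basic}(b). Otherwise $x_*\in O$. Along a ray $x_*+t\xi$, with $\omega(t)=w(x_*+t\xi)-w_*$, we have
\[
(s/t)'=-(\omega'-\omega/t)^2\le0 .
\]
So $O$ and $\overline O$ are star-shaped about $x_*$. The boundary of $O$ lies in finitely many lines $\{s_\Pi=0\}$, none of which passes through $x_*$. Each ray therefore meets $\partial O$ exactly once, and $\overline O$ is a union of triangles with apex $x_*$. Over $\overline O$ we use the cone from $P_*$ to the graph over $\partial O$. Each of its triangles has pairwise taut corners, as required. On the triangle whose outer edge lies in $\Pi$, the new height is
\begin{equation}\label{neww}
w_\Pi+\frac{s_\Pi}{w_*-w_\Pi(x_*)} .
\end{equation}

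\emph{Step 2. Removal of bad facets.}
By induction, let the graph contain $P_1,\dots,P_{n-1}$, and take $P_*=P_n$. After subdividing, we may assume that each $x_i$, $i<n$, is a corner of every bad facet containing it. Let $\Pi$ be bad, and normalize so that $u=w=0$ on $\Pi$. Let $J$ be the set of $i<n$ with $u_i=0$ and $w_i=0$.

For $i\in J$ we have $s_\Pi(x_i)\le0$. Equality holds for at most one such $i$, since the line $\{s_\Pi=0\}$ contains $x_n$. Hence there is an affine function $l$ with
\[
l\ge0\ \text{ on }\Pi\cap\{s\ge0\},\qquad l(x_i)\le0\ \text{ for }i\in J,\qquad l(x_n)\ne0 .
\]
Indeed, if equality never holds, add a small positive constant to $s_\Pi$. If it holds for $i$, then $x_i$ is not interior to the segment $\Pi\cap\{s=0\}$. In that case add a small affine function that vanishes at $x_i$, is nonnegative on this segment, and does not vanish at $x_n$.

Choose $x'$ in the interior of $\Pi\cap O$, and scale $l$ so that $l(x')=1$. Put
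\[
P'=(x',-\oh t^2\nabla l,\,t),\qquad\text{so that}\qquad Q\big((x,0,0)-P'\big)=t^2l(x).
\]
Thus $Q(P_i-P')\le0$ for $i\in J$. For $i<n$ with $i\notin J$, the affine function $Q(P_i-(x,0,0))$ is nonpositive on $\Pi$ and not identically zero. It is therefore negative at $x'$, and $Q(P_i-P')<0$ for small $t$.

For all but countably many $t$, no facet is bad for $P'$. Step~1 then inserts $P'$ and keeps $P_1,\dots,P_{n-1}$. By \eqref{neww}, a new triangle whose outer edge lies in $\Pi'$ can be bad for $P_n$ only if
\[
Q\big(P_{\Pi'}(x_n)-P'\big)=\big(w_n-w_{\Pi'}(x_n)\big)\big(t-w_{\Pi'}(x')\big).
\]
This is a quadratic equation in $t$ with leading coefficient $l(x_n)\ne0$, so we can avoid its roots too. The old facets shrink to smaller convex polygons, and what remains of $\Pi$ does not meet $O$. Hence the number of bad facets has decreased. When none is left, Step~1 inserts $P_n$.
\end{proof}

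We use the lemma to \emph{fill} polygons. Suppose that a closed polygon in $\R^5$ has taut edges, projects one-to-one onto a simple plane polygon, and has corners satisfying the hypotheses of Lemma~\ref{lem:brehm}. Then it bounds the graph of a piecewise affine isometry with finitely many facets.

Our main tool turns a piecewise affine corrugation into a smooth one. Let $f_0$ be piecewise affine on $I=[x_-,x_+]$. We call $f\in C^1(I)$ a \emph{substitute} for $f_0$ if there are points $x_-<x_0<\dots<x_J<x_+$, $J\ge1$, such that:
\begin{itemize}
\item on $[x_-,x_0]$ and on $[x_J,x_+]$, $f$ is affine and equal to $f_0$;
\item on each $(x_{i-1},x_i)$, $f''$ is a nonzero constant;
\item $\int_If'^2=\int_If_0'^2$.
\end{itemize}
For the rest of this section $(x,y)$ are the coordinates in the plane. We write points of $\R^5$ as $(Z;y,u_2)$ with $Z=(x,u_1,w)$, so that
\begin{equation}\label{split}
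Q=Q'(Z)+2yu_2,\qquad Q'(Z)=2xu_1+w^2 .
\end{equation}

\begin{lemma}\label{lem:convert}
Let $n=(0;1,0)$, and let $\Gamma$ be a polygonal arc of the form
\[
\big\{\big((x,U_0(x),f_0(x));\,b(x),\,0\big):x\in I\big\}.
\]
Suppose that the graph of an origami with finitely many facets contains
\[
\Sigma^+=\Gamma+[0,\infty)\,n\quad\text{and}\quad\Sigma^-=\Gamma+[0,1]\,n',\qquad\text{where }\langle n,n'\rangle>0 .
\]
Let $f$ be a substitute for $f_0$. Then there are a number $y_\infty$ and an isometry, equal to the origami outside the projection of $\Sigma^+\cup\Sigma^-$, such that:
\begin{enumerate}[(a)]
\item On $I\times[y_\infty,\infty)$ we have $w=f(x)$ and $u=(U(x),0)$, where $U(x)=U_0(x_-)-\frac12\int_{x_-}^xf'^2$. Elsewhere the isometry is locally piecewise affine.
\item The function $w$ satisfies (P1)--(P3) with a finite set of stars, except that some creases of the original origami may remain unbounded. All creases not contained in the projection of $\Sigma^+$ have height $1$.
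\end{enumerate}
\end{lemma}

By \eqref{sym}, the lemma applies to any two cylinders over a common polygonal arc whose directions satisfy $\langle n,n'\rangle>0$. Indeed, $n$ can always be normalized as above, and then $u_2=\langle P,n\rangle$ is constant on $\Sigma^+$.

\begin{proof}
We approximate the curve $Z(x)=(x,U(x),f(x))$ by finer and finer polygons, place them at increasing values of $y$, and fill the gaps.

\emph{Step 1. The polygons.} For any Lipschitz curve $Z=(x,U,f)$ with $U'=-f'^2/2$ we have
\begin{equation}\label{var}
-Q'\big(Z(x')-Z(x)\big)=\frac12\iint_{[x,x']^2}|f'(s)-f'(t)|^2\,ds\,dt .
\end{equation}
This quantity is nonnegative and grows with the interval. It vanishes only if the curve is straight on $[x,x']$.

Let $N\ge3$ be a large integer. For $j\ge1$ divide each $[x_{i-1},x_i]$ into $N^j$ equal parts. The \emph{inner nodes} of level $j$ are the division points other than $x_0$ and $x_J$. The two \emph{end nodes} are $x_0-N^{-j}(x_1-x_0)$ and $x_J+N^{-j}(x_J-x_{J-1})$. Join the points $Z(x)$ at consecutive nodes by tents \eqref{tent}. The resulting polygon, continued by the two straight ends of $Z$, again satisfies \eqref{var}.

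Lift this polygon to a polygon $\Gamma_j$ in $\R^5$. All its corners get $y=y_j$. The end nodes get $u_2=0$, and the other corners get $u_2=\kappa_j$, where
\[
y_{j+1}-y_j=H2^{-j},\qquad\kappa_j=\kappa H^{-1}2^jN^{-4j}.
\]
The constants $\kappa,y_1,H$ are chosen below. By \eqref{split} the edges of $\Gamma_j$ are taut. Let $y_\infty=\lim y_j$.

\emph{Step 2. The cells.} \emph{Layer $j$} is the trapezoid between the projections of $\Gamma_j$ and $\Gamma_{j+1}$. Vertical segments at the inner nodes of level $j$ cut it into \emph{cells}. At such a node we introduce a chart by \eqref{sym}: we translate, subtract the tangent line of $f$, and measure $x,y,w$ in units $N^{-j}$, $H2^{-j}$, $N^{-2j}$.

In this chart the node is at $Z=0$ and the layer is $0\le y\le1$. Apart from end nodes, the bottom corners have $u_2=\kappa$ and the top corners have $u_2=\kappa':=2N^{-4}\kappa$. Up to such charts, only finitely many configurations of cells occur, and they do not depend on $H$ or $y_1$.

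Over the vertical segment at the node we place the \emph{connector} with corners
\begin{gather*}
C_0=(0;0,\kappa),\qquad C_1=(0;t,\kappa),\qquad C_2=\Big(\big(0,0,\sqrt{s(\kappa-\kappa')}\,\big);\,t+s,\,\tfrac{\kappa+\kappa'}2\Big),\\
C_3=(0;t+2s,\kappa'),\qquad C_4=(0;1,\kappa').
\end{gather*}
Its edges are taut. An end cell is closed by the segment from the bottom end node $D$ to the top end node $D'$, which lies in a facet of the original origami. Each cell now has a boundary polygon with taut edges. We check that $Q\le0$ on all pairs of its corners, choosing $\kappa,N,t,s$ in this order.

(1) Consider a bottom corner other than $D$ and a top corner, in the same cell or in adjacent cells. Then $Q'\le C_*$, where $C_*$ depends only on $f$. The second term in \eqref{split} is at most $-2(\kappa-\kappa')\le-\kappa$. We take $\kappa>C_*$, and the pair is slack.

(2) Consider $D$ and a top corner other than $D'$. Relative to the straight end of $Z$, the first edge of $\Gamma_{j+1}$ has slope
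\[
\Big(\tfrac14f''+\sqrt{\tfrac5{48}}\,|f''|\Big)\frac{x_1-x_0}N\ne0 .
\]
By \eqref{var}, $Q'\le-cN^{-3}$ with $c=c(f)>0$. The second term in \eqref{split} is at most $4\kappa N^{-4}$. For large $N$ the pair is slack. The same bounds apply to the pair $D,C_3$, and symmetric ones hold at the right end.

(3) The pairs $D,C_1$ and $D,C_2$ are slack for small $t$ and $s$, because $Q'$ is negative between distinct nodes.

(4) Among the corners other than $D$, the second term in \eqref{split} is never positive. So by \eqref{var} we have $Q\le0$ for all remaining pairs that do not involve $C_2$.

(5) As $s\to0$, the point $C_2$ tends to $(0;t,\frac{\kappa+\kappa'}2)$. This limit is slack with all top and bottom corners and with the neighboring connectors. For small $s$ the same is true of $C_2$.

The pairwise taut triples are $C_0,C_1$ with the adjacent bottom tip, $C_3,C_4$ with the adjacent top tip, and triples on a straight part of $\Gamma_j$ or $\Gamma_{j+1}$. They satisfy the hypothesis of Lemma~\ref{lem:brehm}. We fill one cell of each type and transport the filling by the charts.

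\emph{Step 3. The connection to $\Sigma^-$.} Let $V_\pm$ be the ends of $\Gamma$. Consider the closed polygon that runs from $V_-$ to $V_-+n'$, along $\Gamma+n'$, to $V_+$, then back along $\Gamma_1$, and returns to $V_-$. For large $y_1$ its projection is simple and its edges are taut.

Let $P$ be a corner of $\Gamma_1$ and $P'$ a corner of $\Gamma+n'$. Then $u_2(P')=\langle n,n'\rangle>0$. If $\kappa_1\le\langle n,n'\rangle/2$, then \eqref{split} shows that $P$ and $P'$ are slack for large $y_1$. Fix such a $y_1$.

By \eqref{var} and (2), $Q'$ is negative between $V_\pm$ and every corner of $\Gamma_1$ except the adjacent end node. We take $H$ so large, that is $\kappa_1$ so small, that all these pairs are slack. The other pairs lie both in $\Gamma_1$ or both on the original origami. A pairwise taut triple likewise lies on a straight part of $\Gamma_1$ or on the original origami. By Lemma~\ref{lem:basic}, the polygon can be filled.

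\emph{Step 4. Conclusion.} We use (a) for $y\ge y_\infty$, and keep the original origami elsewhere. The charts show that the resulting pair is continuous and has bounded gradient, so it is an isometry. In layer $j$ we have $\nabla w=(f',0)+O(N^{-j})$, and the Hessian has mass $O(2^{-j})$. Hence $\nabla w$ is locally of bounded variation and does not jump across $y=y_\infty$.

A crease lifts to a taut segment. Adjacent connectors are slack corner by corner, hence point by point. So within one layer a crease stays in two adjacent cells. By (1) and (2), it cannot cross the whole layer except along $DD'$. These segments are not collinear in consecutive layers, because $N\ne2$. Thus each crease meets a bounded number of cells.

If a crease $S$ lies in the union of the layers, put $c_S=N^{-2j}$, where $j$ is the first layer it meets. Otherwise put $c_S=1$. For a vertex in layer $j$ put $a_V=N^{-2j}$ and $A_V=\operatorname{diag}(N^{-j},2^{-j})$, and use $j=0$ for the other vertices. In these normalizations, the cells within any fixed number of steps of a vertex, with their heights, form one of finitely many pictures. All cones are pointed by Lemma~\ref{lem:basic}(c). This gives (b) for large $\Lambda$.
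\end{proof}

\section{Proof of Proposition~\ref{prop:pattern}}\label{sec:pattern}

We build a model tile, consisting of three wrinkle domains and a thin collar. The collar will absorb the small mismatches that arise when copies of the tile are assembled. It is convenient to use the coordinates
\[
\tilde u=u+x/2,\qquad z=x/2-u,\qquad\text{in which}\qquad x=z+\tilde u,\qquad Q=|\tilde u|^2+w^2-|z|^2 .
\]
This is the change of variables familiar from Minty's work on monotone maps. Recall that $\zeta(t)=\dist(t,\Z)$.

\emph{Step 1. A flexible unit triangle.} Consider the hexagon over a unit equilateral triangle that has $\tilde u=0$, with $w=0$ at the corners $P_i$ and $w=1/2$ at the midpoints $P_{ij}$. Its edges are taut. We fill it explicitly, in the spirit of the pleated triangles of \cite{BZ}; see also \cite{NPS} for a related use of zigzag boundary data.

Let $P_1,P_2$ lie over $(\pm\frac12,0)$ and the center over $(0,\frac1{2\sqrt3})$. Let $O$ lie over the center, with $\tilde u=0$ and $w=1/\sqrt3$. Put $\rho=1-\frac{\sqrt3}2$. For a small angle $\alpha>0$ define
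\[
B_{12}:\qquad z=(0,\rho),\qquad\tilde u=\rho(\sin\alpha,\cos\alpha),\qquad w=\oh ,
\]
and define $B_{23},B_{31}$ by rotation. One checks that $O$ is taut with each $P_i$, and that $B_{12}$ is taut with $P_1,P_{12},P_2$ and $O$. Since $2\rho<\frac1{2\sqrt3}$, the base of $B_{12}$ is interior to the triangle under $P_1P_2O$. We obtain a filling with twelve facets.

All its interior edges are creases, because the corners opposite to each of them are slack:
\[
Q(P_1-P_2)=-1,\qquad Q(O-P_{12})=\tfrac12-\tfrac1{\sqrt3},\qquad Q(B_{12}-B_{31})=3\rho^2-3\big(\tfrac1{2\sqrt3}-\rho\big)^2<0 .
\]
On the boundary, the normal derivative of $w$ has modulus $\tan(\alpha/2)$.

The three vectors $O-P_i$ are linearly independent. So are the four vectors from $P_1,P_{12},P_2,O$ to $B_{12}$, since these four points span $\{\tilde u=0\}$ affinely and $B_{12}$ lies outside that space. We apply the implicit function theorem, first for $O$ and then for the $B_{ij}$. It shows that \emph{every nearby hexagon with taut edges has a nearby filling with the same combinatorics}.

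\emph{Step 2. The tile.} Put $K=\lfloor\lambda^{-\theta}\rfloor$ and $L=K^2$. Let $\Delta$ be an equilateral triangle of side $L$, divided into unit triangles. Let $\Delta'$ be the concentric triangle of side $L-3$. We fill the unit triangles of the \emph{collar} $\Delta\setminus\Delta'$ by Step~1, using mirror images on adjacent triangles.

For $z\in\Delta'$ let $d(z)$ be the distance to the nearest side. Let $t(z)$ be the arclength coordinate of the nearest point on that side, measured from a corner. The angle bisectors cut $\Delta'$ into three parts. On each part $(t,d)$ are orthonormal coordinates, and $\zeta(t(z))$ is continuous across the bisectors. Let $\mathbf e$ be a unit vector parallel to one side. Define $\vartheta$ by $\vartheta(0)=0$, with $\vartheta'=-1$ on the intervals $\sqrt3\,[iK,iK+1]$, $i\ge0$, and $\vartheta'=1$ elsewhere. Put
\begin{equation}\label{roof}
\tilde u=\vartheta(d(z))\,\mathbf e,\qquad w=\zeta(t(z)).
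\end{equation}

The form $Q$ vanishes on the tangent planes of this surface. The inward normals $\nu$ of the sides satisfy $|\mathbf e\cdot\nu|\le\sqrt3/2$. Hence $z\mapsto x=z+\tilde u$ is a uniformly bi-Lipschitz map of $\Delta'$ onto itself, fixing the boundary. So \eqref{roof} is the graph of a piecewise affine isometry, and it matches the collar.

Along $\partial\Delta'$ the crests of \eqref{roof} have direction $\nu-\mathbf e$, which is not normal to the side. For small $\alpha$, therefore, all edges on $\partial\Delta'$ are creases. We fix such an $\alpha$. If the tile is extended to the plane by reflections, then all edges of the collars are creases, and all their endpoints are pointed vertices. Both properties survive small perturbations of the collars.

The lines $d\in\sqrt3\,\Z$ meet the bisectors at integer values of $t$. Consequently only finitely many local pictures occur in the tile, independently of $K$.

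\emph{Step 3. Assembly.} We use isothermal coordinates for $\mu$. There is a bi-Lipschitz diffeomorphism $\Phi$ of $\R^2$, with $D\Phi\in C^{1/2}$, such that $2D\Phi^T(\mu\circ\Phi)D\Phi=a^2I$ for a positive function $a$. It is the inverse of the principal solution of a Beltrami equation with compactly supported Lipschitz coefficient \cite[Chapters 5 and 15]{AIM}.

Let $M$ be a large constant, to be fixed in Step~4. Put $\ell_0=M\lambda$ and $\ell=L\ell_0$. Our triangulation is the image of the equilateral lattice of side $\ell$ under the piecewise affine interpolant of $\Phi$. We identify each lattice triangle with $\ell_0\Delta$ by reflections. Each triangle $T$ then has a parametrization $x=x_T+\ell_0A_T\hat x$, $\hat x\in\Delta$. The constant matrix
\[
\mu_T:=G(0,p_\ell)+\eps_\ell-G(u_\ell,q_\ell)\quad\text{on }T
\]
equals $\mu+O(\ell)$. Hence $2A_T^T\mu_TA_T=a_T^2I+O(\ell^{1/2})$, where $a_T\sim1$ is a nearby value of $a$.

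We first prescribe the pair on the edges. On the edge $x+s\xi$, $0\le s\le1$, put
\begin{equation}\label{edge}
w^0-q_\ell=\frac{\sqrt{2\mu_T\xi\cdot\xi}}L\,\zeta(Ls),\qquad u^0-u_\ell=-(w^0-q_\ell)\,b .
\end{equation}
Here $b$ is the mean of the two adjacent values of $\nabla q_\ell$. The number $\mu_T\xi\cdot\xi$ is the same for both adjacent triangles, so this is well defined. The tangential component of the equation in (a) holds along the edge.

Inside $T$ we write
\[
w^0=q_\ell+\ell_0a_T\hat w,\qquad u^0=u_\ell+\mu_T(x-x_T)-\ell_0a_T\hat w\,\nabla q_\ell+\ell_0a_T^2A_T^{-T}\hat u .
\]
The equation in (a) then says exactly that $(\hat u,\hat w)$ is an isometry on $\Delta$. The data \eqref{edge} become a polygon with taut edges, on which
\[
|\hat u+\hat x/2|+|\hat w-\zeta|\lesssim L\ell^{1/2}\lesssim\lambda^{1/2-3\theta}\to0 .
\]
We keep \eqref{roof} on $\Delta'$ and put tents \eqref{tent} over the remaining edges of the unit triangles of the collar. The resulting hexagons are uniformly close to the standard one, and we fill them by Step~1.

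\emph{Step 4. Sinusoidal wrinkles.} For $\varkappa\in2\pi\mathbb N$ consider
\[
\bar f(t)=\frac{\sqrt2}\varkappa\sin\Big(\varkappa t-1+\frac\pi4\Big)\qquad\text{on }I_\varkappa=\Big[\frac1\varkappa,\,1+\frac1\varkappa\Big].
\]
At both ends it has the same value and slope as $\zeta$. Also $\int\bar f'^2=1$ and $\int\varkappa^{-2}\bar f''^2+\varkappa^2\bar f^2=2$.

We claim that $\bar f$ is an $H^2$ limit of substitutes for $\zeta$. Keep the data at the left end, and approximate $\bar f''$ by step functions that vanish exactly on two short end intervals. Three conditions must be restored: the value and the slope at the right end, and the value of $\int f'^2$. As functionals of $f''$, their linearizations span the integrals against $1$, $t$ and $\bar f$. These are independent on the indicator functions of three short intervals in a strictly convex arc of $\bar f$. By the implicit function theorem, adding small multiples of these indicators restores the conditions.

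We may therefore fix a substitute $f_\varkappa$ with
\[
\int_{I_\varkappa}\varkappa^{-2}f_\varkappa''^2+\varkappa^2f_\varkappa^2\,dt\le2+\delta/2 .
\]

Consider one of the three parts of $\Delta'$ in a triangle $T$. On the \emph{bands} where $\vartheta'=1$, the gradient of $t$ with respect to $x$ is a constant vector $\Xi/\ell_0$. We have $|\Xi|\sim1$, with bounds independent of $M$. Choose $\varkappa\in2\pi\mathbb N$ nearest to $M/|\Xi|$, and cut each band into strips $t\in j+I_\varkappa$, $j\in\Z$.

At the lower end of a strip, two cylinders meet along a polygonal arc. In the coordinates $(z,\tilde u,w)$ their directions are $n=(\nu,\mathbf e,0)$ and $n'=\frac12(-\nu,\mathbf e,0)$, so $\langle n,n'\rangle=1$. At the upper end the directions are $-n$ and $-n'$. We apply Lemma~\ref{lem:convert} at both ends of every strip whose distance from the bisectors is at least $1$. For large $K$ the two constructions agree in the middle. Different strips are modified on sets with disjoint interiors. This completes the definition of $(u^0,w^0)$.

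Away from the ends of such a strip, $v:=w^0-q_\ell$ equals $\ell_0a_Tf_\varkappa(t-j)$. There
\[
|\nabla v|^2=a_T^2|\Xi|^2f_\varkappa'^2,\qquad
\lambda^2|\nabla^2v|^2+\lambda^{-2}v^2=a_T^2|\Xi|^2\Big(\frac{|\Xi|^2}{M^2}f_\varkappa''^2+\frac{M^2}{|\Xi|^2}f_\varkappa^2\Big).
\]
We fix $M$ so large that, on integrating across the strip,
\begin{equation}\label{ratio}
\int\lambda^2|\nabla^2v|^2+\lambda^{-2}v^2\le(2+\delta)\int|\nabla v|^2 .
\end{equation}
Only finitely many values of $\varkappa$ now occur, and hence only finitely many instances of Lemma~\ref{lem:convert}.

\emph{Step 5. Verification.} The bounds in (a) follow from $|\hat w|+|\nabla\hat w|+|\nabla\hat u|\lesssim1$ and $|\hat u|\lesssim L$, together with $|q-q_\ell|\lesssim\ell^2=o(\lambda)$.

For (b), use the heights and charts of Lemma~\ref{lem:convert} in its layers, composed with $MA_T$. Elsewhere use height $1$ and the chart $MA_T$. Inside $\Delta'$ only finitely many local pictures occur, up to the factors $a_T$ and $A_T$, which stay in compact sets. The charts of adjacent triangles differ from mirror images by $o(1)$, and $\nabla q_\ell$ jumps by $O(\ell)$. Hence the collars are uniformly small perturbations of those in Step~2. They have the same creases, with jumps bounded away from zero, and uniformly pointed vertices. This gives (P1)--(P3) with $\cK$ and $\Lambda$ independent of $\lambda$.

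For (c), take the union of the converted strips. Remove a fixed length at both ends of each strip, and a fixed number of strips at both ends of each band, so that what is left has distance at least $2\lambda$ from all creases. Let $\cW$ be the complement of what is left. In each triangle its area fraction is $O(1/K+K/L)=O(\lambda^\theta)$. Finally, on $T$ we have
\[
\oh\nabla v\otimes\nabla v=\mu_T-e\big(u^0-u_\ell+v\nabla q_\ell\big).
\]
By \eqref{edge}, the vector in parentheses is $O(\lambda\ell)$ on $\partial T$. So $\int_T|\nabla v|^2=2|T|(\tr\mu_T+O(\lambda))$. Summing \eqref{ratio} over the triangles that meet $D$, and using $|q-q_\ell|=o(\lambda)$, proves (c).\qed

\section{Proof of Proposition~\ref{prop:round}}\label{sec:round}

\emph{Step 1. One crease.} Let $f_*$ be the even $C^1$ function that equals $|x|$ for $|x|\ge\frac12$, and whose derivative interpolates linearly the values $0,s,1$ at $0,\frac14,\frac12$. Here $s>0$ solves $2s^2+s=5$. Then $f_*$ is a substitute for $|x|$ on $[-1,1]$. To \emph{round} the crease of $l\pm|\xi|$ at height $c$ means to apply the modification
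\begin{equation}\label{strip}
\phi=\pm\big(cf_*(\xi/c)-|\xi|\big),\qquad\psi=-\phi\nabla l-\frac{\nabla\xi}2\int_{-\infty}^\xi\big(f_*'(t/c)^2-1\big)\,dt .
\end{equation}
It is supported in $\{|\xi|\le c/2\}$.

A \emph{resolution} of a star $(\Psi,(c_S))$ in $B_\varrho$ is a modification of $\Psi$ which, outside $B_\varrho$, rounds each crease $S$ at height $c_S$ in disjoint strips and does nothing else. It may create new creases inside $B_\varrho$. We will construct resolutions that leave no creases at all.

\emph{Step 2. A first resolution.} The pair
\[
u=(-x/2,\ -y/2\mp|x|),\qquad w=\big|\,y\pm|x|\,\big|
\]
is an origami. Along the arc over $\{y=\mp|x|,\ |x|\le1\}$, two cylinders meet. In the coordinates $(x,u,w)$ their directions are $n=(e_2,-e_2/2,1)$ and $n'=(-e_2,e_2/2,1)$, and $\langle n,n'\rangle=2$.

Lemma~\ref{lem:convert} changes $w$ inside $\{|x|\le1,\ y\ge-2\}$ to a function $W_\pm$ that equals $y\pm f_*(x)$ there for large $y$. Three unbounded creases remain, each of height $1$. Let $\cK_0$ be the finite set of stars of $W_\pm$ and $-W_\pm$. We enlarge $\cK$ so that it contains $\cK_0$, and so that together with $(\Psi,(c_S))$ it contains the stars $\pm\Psi$ with all heights equal to $1$. The enlarged set is still compact.

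Take $\fs=(\Psi,(c_S))\in\cK$. After subtracting a linear function and perhaps changing sign, we have $\Psi>0$ away from the origin. We reflect the tip of the cone, replacing $\Psi$ by $t+|\Psi-t|$ for a large $t$. This does not change $\nabla\Psi\otimes\nabla\Psi$.

On the two sectors adjacent to a crease $S$ we have $\Psi=l_S\pm|\xi_S|$. In the coordinates $(x,y)=(\xi_S,\,l_S-t)/c_S$, the reflected cone equals $t+c_S\big|\,y\pm|x|\,\big|$. For large $t$ the half-strips $\{|x|\le2,\ y\ge-3\}$ are disjoint and lie in their respective pairs of sectors. On each of them we use $t+c_SW_\pm$.

The resulting function $w_1^\fs$ comes from a resolution of $\fs$. It is itself a pattern. Give height $1$ to the creases that link the copies of $W_\pm$ to each other and to the origin, and keep the heights of $W_\pm$ on all other creases. The star at the origin is $-\Psi$ with unit heights. All other stars lie in $\cK_0$, because the dilation by $c_S$ does not change cones.

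By compactness there are $\Lambda_1$ and $\varrho$, depending only on $\cK$, with the following property. Every $w_1^\fs$ is a $(\cK,\Lambda_1)$-pattern, it resolves $\fs$ in $B_\varrho$, and its set $\cN$ lies in $B_\varrho$. Since its ellipses are disjoint,
\begin{equation}\label{area}
\sum_V|\det A_V|\le\Lambda_1^2\varrho^2 .
\end{equation}

\emph{Step 3. Inserting resolutions into a pattern.} Suppose we are given resolutions in $B_\varrho$ of all stars in $\cK$. Assume that they are uniformly bounded in $H^1\times W^{1,4}$ on $B_{2\varrho}$, and that their Hessians are measures of uniformly bounded mass there. Let $w$ be a $(\cK,\Lambda)$-pattern, and let $\omega\le\min\{\Lambda^{-2},(4\varrho\Lambda)^{-1}\}$.

On $Y_S$ we round $S$ at height $\omega c_S$. On $Y_V$ we use the resolution of $\fs_V$, transported by \eqref{sym} with $A=\omega A_V$ and $a=\omega a_V$. Outside the \emph{core} $V+\omega A_VB_\varrho$, it rounds each crease at height $\omega c_S$. So the two definitions match.

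By (P2), the transport multiplies first derivatives of $\phi$ by at most $a_V|A_V^{-1}|\le\Lambda^2$. It multiplies second derivatives by at most $\Lambda/\omega$, and areas by $\omega^2|\det A_V|$. Outside the cores, $\phi$, $\psi$, their gradients and the Hessian of $w+\phi$ are bounded by a constant $C_\omega$.

The accumulation of creases causes no extra singular part. To see this, use in each $Y_V$ a cutoff equal to $1$ on the concentric ellipse of half the size. This writes $(\psi,\phi)$ as a sum of compactly supported terms, one for each vertex and one for each crease. For each term, the integrals of $|\nabla\psi|^2$ and $|\nabla\phi|^4$ and the mass of $\nabla^2\phi$ are at most a constant times the area of the sets $Y_V,Y_S$ involved. These areas are locally summable, and the supports have bounded overlap. Hence $(\psi,\phi)$ is a modification of $w$. The singular part of $\nabla^2(w+\phi)$ consists only of the transported singular parts in the cores.

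\emph{Step 4. Iteration.} Define $w_{i+1}^\fs$ by inserting the resolutions $\{w_i^{\fs'}\}_{\fs'\in\cK}$ into the pattern $w_1^\fs$, with the same $\omega$ for every $i$. This is again a resolution of $\fs$ in $B_\varrho$. Write $\nabla^2w_i^\fs=H_i^\fs\,dx+\nu_i^\fs$ with $\nu_i^\fs$ singular, and put
\[
I_i=\sup_\fs\int_{B_\varrho}|H_i^\fs|^r\,dx,\qquad J_i=\sup_\fs|\nu_i^\fs|(\R^2),\qquad D_i=\sup_\fs\int|\nabla(w_{i+1}^\fs-w_i^\fs)|^4\,dx .
\]
These are finite for $i=1$. By Step~3 and \eqref{area},
\[
I_{i+1}\le C_\omega+C_1\omega^{2-r}I_i,\qquad J_{i+1}\le C_1\omega J_i,\qquad D_{i+1}\le C_1\omega^2D_i ,
\]
where $C_1=\Lambda_1^{10}\varrho^2$ does not depend on $\omega$.

Since $r<2$, we can fix $\omega$ with $C_1\omega^{2-r}\le1/2$. Then $I_i$ is bounded, while $J_i$ and $D_i$ decay geometrically. So $w_i^\fs$ converges in $W^{1,4}_{\rm loc}$, and the limit lies in $W^{2,r}_{\rm loc}$, with bounds uniform in $\fs$.

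The corresponding displacements $\psi_i^\fs$ do not depend on $i$ outside $B_\varrho$. Their symmetric gradients $G(0,\Psi)-G(0,w_i^\fs)$ converge in $L^2_{\rm loc}$. By Korn's inequality they converge in $H^1_{\rm loc}$. The limits are resolutions of class $W^{2,r}_{\rm loc}$, and their components $\phi$ are uniformly bounded by Morrey's inequality.

Finally, insert these limits into the given pattern by Step~3, with an $\omega$ that depends only on $\Lambda$ and $\varrho$. No singular part remains, so $w+\phi\in W^{2,r}_{\rm loc}$. The integrand in Proposition~\ref{prop:round} is bounded on $\cN$ outside the cores, and its integral over the core at $V$ is at most $C|Y_V|$. Each $Y_V$ has diameter at most $2$, so summation gives the stated estimate. This proves Proposition~\ref{prop:round} and completes the proof of Theorem~\ref{thm}.\qed

\end{document}
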